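# A short proof of the hyperuniform Delone realization theorem, with a spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Björklund proved that every essentially free ergodic action of $\mathbb R^d$, $d\ge2$, is isomorphic to a maximally rigid Delone point process whose Bartlett spectrum vanishes at the origin to any prescribed finite order. He also proved a version with rotations and a one-dimensional version. We give a short proof of these theorems. Cell-by-cell moment matching is replaced by one application of the contraction principle, which makes the spectrum vanish on a whole neighbourhood of the origin. In particular, isotropic mixing stealthy point processes exist for every $d\ge2$. In dimension one, the logarithmic discrepancy bound improves to any unbounded rate.

## 1. Introduction

### Definitions

Let $K\le O(d)$ be closed. Let $G=\mathbb R^d\rtimes K$ be the group of isometries $u\mapsto ku+a$ with $k\in K$, and let $\tau_a$ be translation by $a$. An *action* is a probability-preserving Borel action of $G$ on a standard probability space $(X,\mu)$. We write $|A|$ for Lebesgue measure, $B_r$ for the open ball of radius $r$ about $0$, and
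$$\hat f(\xi)=\int f(u)e^{-2\pi i u\cdot\xi}\,du,\qquad P(f)=\sum_{u\in P}f(u).$$

A *Delone realization* is a Borel map $x\mapsto P_x$ from an invariant conull Borel set $X_0$ to the locally finite subsets of $\mathbb R^d$, such that $P_{gx}=gP_x$ and the sets $P_x$ are uniformly separated and uniformly relatively dense. It is *generating* if it is injective.

This is the same as a $K$-invariant (generating) Delone translation cross-section in the language of [B1]. Indeed, $Y=\{x\in X_0:0\in P_x\}$ is Borel and $K$-invariant, and its return set $\{u:\tau_{-u}x\in Y\}$ is $P_x$.

Under $\mu$, the set $P_x$ is a stationary point process. Its *Bartlett spectrum* is the translation-bounded positive measure $\sigma$ satisfying
$$\operatorname{Var}P_x(f)=\int|\hat f|^2\,d\sigma$$
for all Schwartz functions $f$ [DV, §8.2]. The process is *stealthy* if $\sigma$ vanishes near $0$. It is *maximally rigid* if, for every bounded Borel set $A$, the set $P_x$ is almost surely a Borel function of $P_x\setminus A$.

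### Previous results

**Theorem (Björklund [B1, Theorems 1.2 and 1.1]).** *Consider an essentially free action whose translations act ergodically.*

1. *Let $d\ge2$ and $p\ge1$. For every sufficiently large $\rho$ there is a generating, maximally rigid Delone realization of intensity $\rho$ with $\sigma(B_\varepsilon)=o(\varepsilon^{2p})$ as $\varepsilon\downarrow0$. If $2p>d+1$, then also $\operatorname{Var}\#(P_x\cap B_R)=O(R^{d-1})$.*
2. *Let $G=\mathbb R$. For every sufficiently large $\rho$ there is a generating, maximally rigid Delone realization of intensity $\rho$ with $\bigl|\#(P_x\cap I)-\rho|I|\bigr|\le C_\rho\log(2+|I|)$ for all $x\in X_0$ and all bounded intervals $I$.*

I know of no proof other than the one in [B1]. Without a prescribed action, finite-order suppression by moment matching is due to Gabrielli, Joyce and Torquato [GJT] and to Lotz and Klatt [LK].

Björklund [B2] constructed generating stealthy realizations of actions induced from a lattice. These actions are never weakly mixing, and [B2, §1.2] records as open the existence of a weakly mixing stealthy point process for $d\ge2$. The paper [B1] leaves open whether suppression beyond finite order constrains the action when $d\ge2$. It also leaves open whether sublogarithmic discrepancy is possible when $d=1$.

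### What is new

We prove the following stronger statements by a shorter argument. Neither requires ergodicity or large intensity.

**Theorem A.** *Let $d\ge2$. There are $c,D>0$, depending only on $d$, such that every essentially free action has, for every $\rho>0$, a Delone realization of intensity $\rho$ with the following properties for all $x,x'\in X_0$.*

* **(a)** *If $P_x\triangle P_{x'}$ is finite, then $x=x'$.*
* **(b)** *$P_x(f)=\rho\int f$ for every Schwartz function $f$ with $\operatorname{supp}\hat f\subset B_{c\rho^{1/d}}$.*
* **(c)** *For every bounded Borel set $A$,*
$$\bigl|\#(P_x\cap A)-\rho|A|\bigr|\le\rho\,\bigl|\{y:\operatorname{dist}(y,\partial A)\le D\rho^{-1/d}\}\bigr|.$$

**Theorem B.** *Let $G=\mathbb R$, and let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing and unbounded. Every essentially free action has, for every $\rho>0$, a Delone realization of intensity $\rho$ satisfying (a) and*
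$$\bigl|\#(P_x\cap I)-\rho|I|\bigr|\le\omega(|I|)+C$$
*for all $x\in X_0$ and all bounded intervals $I$. Here $C$ is an absolute constant.*

Property (a) gives generation and maximal rigidity, and (b) gives stealthiness. Section 6 deduces Björklund's theorem and its corollaries. Theorems A and B also settle the three questions above. Theorem B is sharp, since bounded discrepancy is impossible for weakly mixing flows [B1, §3.5].

### Why the proof is simpler

As in [B1], we take a cross-section, round the masses of its Voronoi cells to integers, and store labels in short distances.

In [B1], each cell is then filled evenly by an equal-mass discretization of convex bodies. A simplex marker and a reservoir of spare points are inserted, and the polynomial moments of the cell are corrected. Spectral decay is derived from Taylor primitives of the error and their covariance spectra.

Here all the points of a cell are put on one tiny segment, whose length is the label. One vector field, given by Lemma 1, translates the segments and produces (b) exactly. No discretization, separate markers, moments or decay estimates are needed.

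For the rounding, [B1] invokes the measured one-ended forest theorem of [CGMT] when $d\ge2$, and multiple Rokhlin towers when $d=1$. We prove what is needed directly. Apart from textbook analysis and the Lusin–Novikov and Lusin–Souslin theorems, Theorems A and B use only the classical existence of cross-sections, which is also the starting point of [B1].

**Fact** ([Ke, Corollary 1.2], [S, Theorem 2.4]). *Let a locally compact Polish group act in a Borel way on a standard Borel space $X$, and let $U$ be a compact symmetric neighbourhood of the identity. There is a Borel set $\mathcal C\subset X$ such that the sets $Uz$, $z\in\mathcal C$, are pairwise disjoint and $U^2\mathcal C=X$.*

Several ideas have precedents. Kargaev [Ka] and Kolountzakis and Lev [KL] used fixed-point arguments to create spectral gaps from decaying perturbations of $\mathbb Z$. Joining ever sparser nets by paths and applying Borel–Cantelli comes from [CGMT, §2]. Borel rounding of flows appears in [MU]. The greedy construction of nets is from [KST].

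## 2. Opening a spectral gap

This section is deterministic. It shows that an atomic measure obtained from Lebesgue measure by a bounded transport can be smoothly displaced so that it integrates all low frequencies exactly.

**Lemma 1.** *There is $\delta=\delta(d)>0$ with the following property. Let $(\varphi_i)$ be a countable family of nonnegative Borel functions on $\mathbb R^d$ with $\sum_i\varphi_i=1$ almost everywhere. Let $L>0$ and $u_i,s_i\in\mathbb R^d$ satisfy*
$$|y-u_i|\le L,\quad |y-s_i|\le L\qquad\text{whenever }\varphi_i(y)\ne0 .$$
*Then there is a $\frac12$-Lipschitz field $v:\mathbb R^d\to\mathbb R^d$ with $|v|\le L/\delta$ such that*
$$\sum_i\Bigl(\int\varphi_i\Bigr)f\bigl(u_i+v(s_i)\bigr)=\int f\tag{1}$$
*for every Schwartz function $f$ with $\operatorname{supp}\hat f\subset B_{\delta/L}$. The construction of $v$ commutes with isometries and preserves Borel dependence on a parameter.*

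*Proof.* Fix a real radial Schwartz function $\psi$ with $\hat\psi=1$ on $B_1$. Put
$$H(a)=\sup_{|b-a|\le1}\max\bigl(|\psi(b)|,|\nabla\psi(b)|,\|D^2\psi(b)\|\bigr),$$
$$M=\int H\ge1,\qquad r=\frac1{6M},\qquad\delta=r^2 .$$
The function $H$ decays faster than any power. This justifies the differentiations under the integral and the uses of Fubini's theorem below. After a dilation we may assume $L=\delta$.

For a $C^1$ field $v$, put $[v](a)=\max(|v(a)|,\|Dv(a)\|)$ and $\|v\|=\sup_a[v](a)$. The ball $\mathcal B=\{v:\|v\|\le r\}$ is complete. For $v\in\mathcal B$, set
$$z_i(y)=u_i+v(s_i)-y,$$
so that $|z_i(y)|\le\delta+r\le 2r$ wherever $\varphi_i(y)\ne0$. Define
$$Tv(a)=(\psi*v)(a)-\sum_i\int\varphi_i(y)\,z_i(y)\int_0^1\psi\bigl(a-y-tz_i(y)\bigr)\,dt\,dy .$$
The last term is the flux of the transport $y\mapsto u_i+v(s_i)$, smoothed by $\psi$.

*A fixed point satisfies (1).* Let $\operatorname{supp}\hat f\subset B_1$. Then $\int\nabla f(a)\psi(a-b)\,da=\nabla f(b)$ for every $b$. Hence
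$$\begin{aligned}\int\nabla f\cdot(v-Tv)&=\sum_i\int\varphi_i(y)\int_0^1z_i(y)\cdot\nabla f\bigl(y+tz_i(y)\bigr)\,dt\,dy\\&=\sum_i\int\varphi_i(y)\Bigl(f\bigl(u_i+v(s_i)\bigr)-f(y)\Bigr)dy .\end{aligned}$$
If $Tv=v$, this is (1).

*The map $T$ is a contraction of $\mathcal B$.* For $z\in\mathbb R^d$, put
$$E_z(a)=z\int_0^1\bigl(\psi(a-tz)-\psi(a)\bigr)dt .$$
Then
$$E_z(a)-E_{z'}(a)=(z-z')\int_0^1\bigl(\psi(a-tz)-\psi(a)\bigr)dt+z'\int_0^1\bigl(\psi(a-tz)-\psi(a-tz')\bigr)dt .$$
The mean value inequality, applied to $\psi$ and to $\nabla\psi$, gives
$$[E_z-E_{z'}]\le\max(|z|,|z'|)\,|z-z'|\,H\qquad(|z|,|z'|\le1).\tag{2}$$
Since $\sum_i\varphi_i=1$, we can rewrite $T$ as
$$Tv(a)=\sum_i\int\varphi_i(y)\Bigl\{\bigl(v(y)-v(s_i)+y-u_i\bigr)\psi(a-y)-E_{z_i(y)}(a-y)\Bigr\}dy .$$
Replace $v$ by $v'\in\mathcal B$. Where $\varphi_i(y)\neq0$, the vector $v(y)-v(s_i)$ changes by at most $\delta\|v-v'\|$, and $z_i(y)$ changes by at most $\|v-v'\|$. Therefore (2) gives
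$$\|Tv-Tv'\|\le M(\delta+2r)\|v-v'\|\le\tfrac12\|v-v'\| .$$
Using (2) with $z'=0$, we also get
$$\|T0\|\le M(\delta+\delta^2)\le r/3 .$$
So $T$ maps $\mathcal B$ into itself and has the fixed point $v=\lim_nT^n0$.

As $\psi$ is radial, each iterate $T^n0$ is equivariant under isometries applied to the data. If the data are Borel in a parameter, each iterate is jointly Borel in the parameter and $a$. Both properties pass to the limit. ∎

## 3. Labelled sites

We now begin the proofs of Theorems A and B. After discarding an invariant null set, the action is free.

**Scaling.** It suffices to treat one intensity. Let $\Lambda u=\lambda u$ with $\lambda>0$. Then $g\star x=(\Lambda^{-1}g\Lambda)x$ is another free action of $G$. If $P'_x$ realizes this action, then $\Lambda^{-1}P'_x$ realizes the original one. Intensity is multiplied by $\lambda^d$, frequencies by $\lambda$, and lengths by $\lambda^{-1}$. In Theorem B, use the rate $\omega(\cdot/\lambda)$ for $P'$. We therefore fix
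$$\rho=\frac{7^d+2}{|B_{1/2}|}.$$

**Sites.** Apply the Fact with $U=\{g:|g0|\le\frac12\}$, and put
$$\Gamma_x=\{g\in G:g^{-1}x\in\mathcal C\},\qquad S_x=\{g0:g\in\Gamma_x\}.$$
We call the points of $S_x$ *sites*. Note that $\Gamma_{hx}=h\Gamma_x$ for $h\in G$.

*Distinct elements of $\Gamma_x$ give sites more than $1$ apart.* Suppose $g,g'\in\Gamma_x$ and $|g0-g'0|\le1$. Let $\tau$ be translation by the midpoint of $g0$ and $g'0$. Then $\tau^{-1}g,\tau^{-1}g'\in U$, so $\tau^{-1}x$ lies in both $Ug^{-1}x$ and $Ug'^{-1}x$. Thus $g^{-1}x=g'^{-1}x$, and $g=g'$ by freeness.

*Every $y\in\mathbb R^d$ is within distance $1$ of a site.* Write $\tau_{-y}x=hz$ with $h\in U^2$ and $z\in\mathcal C$. Then $\tau_yh\in\Gamma_x$, and $|\tau_yh0-y|=|h0|\le1$.

**Labels.** Fix a Borel injection $\beta:\mathcal C\to[\frac1{40},\frac1{20}]$ and a unit vector $e_1$. Give the site $s=g0$, where $g\in\Gamma_x$, the *label* $b_x(s)=\beta(g^{-1}x)$ and the unit *direction* $e_x(s)=ge_1-g0$. Then
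$$b_x(s)=b_{x'}(s')\quad\Longrightarrow\quad x'=hx\ \text{ and }\ s'=hs\ \text{ for some }h\in G.\tag{3}$$
Indeed, if $s'=g'0$ with $g'\in\Gamma_{x'}$, take $h=g'g^{-1}$. By freeness, the sites of one $S_x$ have distinct labels. Whenever we choose a nearest site, we break ties by least label.

**Measurability and equivariance.** Everything below is computed from the sites, labels and directions by explicit rules that commute with $G$. By Lusin–Novikov, $\Gamma_x$ can be listed without repetition by a sequence of Borel functions of $x$. In terms of this list, our rules involve only countably many comparisons, sums, integrals and limits. Hence all the objects are Borel and equivariant in $x$. We often drop $x$ from the notation.

**Nets.** Fix $R_0=1$ and $R_{n+1}\ge4R_n$. For $d\ge2$ take $R_n=4^n$. For $d=1$ choose the $R_n$ so that also $\omega(R_n)\ge2n$.

We construct $S=S^0\supset S^1\supset\cdots$ such that points of $S^n$ are more than $R_n$ apart, and every point of $S^{n-1}$ is within $R_n$ of $S^n$.

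List the rational intervals as $J_1,J_2,\dots$. Give $s\in S^{n-1}$ the least colour $j$ such that, among the sites within $R_n$ of $s$, exactly $s$ has its label in $J_j$. Sites of the same colour are more than $R_n$ apart. Go through the colours in order, keeping each site that is more than $R_n$ from all sites kept earlier. The kept sites form $S^n$.

Every point of $\mathbb R^d$ is then within $R_0+\dots+R_n<2R_n$ of $S^n$. We will also use the volume bound: a set with mutual distances greater than $R$ has at most $(1+2t/R)^d$ points in a closed ball of radius $t$.

## 4. Integer masses

Let $W_s$ be the closed Voronoi cell of the site $s$, and let $m(s)=\rho|W_s|$. The cells partition $\mathbb R^d$ up to a null set, and $s+B_{1/2}\subset W_s\subset s+\overline{B_1}$. Thus
$$7^d+2\le m(s)\le\rho|B_1| .$$
We round these masses by sending them to infinity along walks and rounding the resulting flow. A *walk* is a sequence of sites, with repetitions allowed. An *edge* of a family of walks is an ordered pair $(s,t)$ that occurs as a step of one of them.

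**Lemma 2.** *For all $x$ in an invariant conull Borel set $X_0$ there are infinite walks $\gamma_w$, one starting at each site $w$, Borel and equivariant in $x$, such that:*

1. *each site is visited only finitely many times by all the walks together;*
2. *at most $7^d$ edges start at any site, and at most $7^d$ end there;*
3. *if $d\ge2$, every edge has length at most $3$;*
4. *if $d=1$ and $I$ is an interval with $|I|\le R_n$, at most $2n+3$ edges have exactly one end in $I$.*

*Proof for $d\ge2$.* For $a\in S^n$, let $a'$ be the nearest point of $S^{n+1}$, so that $|a-a'|\le R_{n+1}$. Cut $[a,a']$ into $R_{n+1}$ equal pieces, and replace each division point by its nearest site. This gives a walk from $a$ to $a'$ with steps of length at most $3$, which we call a *leg of order $n$*. It visits at most $5R_n$ sites, all within $5R_n$ of $a$.

The walk $\gamma_w$ starts at $w$ and follows legs of orders $0,1,2,\dots$ in turn. Property 3 holds, and it implies property 2 by the volume bound.

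Let $Z^n_x$ be the set of sites on legs of order $n$. A leg of order $n$ that meets $B_{R_n}$ starts in $B_{6R_n}$, so there are at most $13^d$ such legs. Hence
$$\#(Z^n_x\cap B_{R_n})\le5\cdot13^dR_n .$$
The stationary point process $Z^n_x$ therefore has intensity $O(R_n^{1-d})$. This is summable in $n$ because $d\ge2$. So, almost surely, $\sum_n\#(Z_x^n\cap B_R)<\infty$ for every $R$.

Let $X_0$ be the set of $x$ for which each site lies in only finitely many $Z^n_x$. This set is Borel, invariant and conull. For $x\in X_0$, each site lies on finitely many legs. The leg of order $n$ starting at $a$ is used by $\gamma_w$ only if $|w-a|\le R_1+\dots+R_n$, hence by finitely many walks. This proves property 1.

*Proof for $d=1$.* Take $X_0=X$. Give the sites in $S^n\setminus S^{n+1}$ *level* $n$. At most one site lies in every $S^n$; if there is one, give it level $0$. Consecutive points of $S^n$ are less than $4R_n\le R_{n+1}$ apart, so they cannot both lie in $S^{n+1}$. Hence the sites of each level are unbounded in both directions.

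If $s$ has level $n$, let $s^+$ be the first site to its right of level $n$ or $n+1$, and call $(s,s^+)$ an edge of level $n$. Put $\gamma_w=(w,w^+,w^{++},\dots)$. Edges of the same level span intervals with disjoint interiors. So a site of level $n$ has at most two incoming edges, of levels $n$ and $n-1$, and one outgoing edge. This gives property 2.

Each walk visits a site at most once. If infinitely many walks visited $t_0$, König's lemma would give sites $t_0>t_1>\cdots$ with $t_{j+1}^+=t_j$. Their levels do not increase, so they eventually equal some $n$. Then there would be no sites of level $n+1$ far to the left, a contradiction. This gives property 1.

Finally, let $|I|\le R_n$. For each level below $n$, at most two edges of that level have exactly one end in $I$. Edges of level at least $n$ have both ends in $S^n$. The interval $I$ contains at most one point of $S^n$, and that point lies on at most three edges. This gives property 4. ∎

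**Rounding.** Define the flow
$$F(s,t)=\sum_{w}m(w)\cdot\#\{\text{steps of }\gamma_w\text{ from }s\text{ to }t\},$$
which is finite by property 1. The walk $\gamma_w$ leaves $s$ as often as it enters $s$, except that it leaves once more if $s=w$. Thus
$$m(s)=\sum_t\bigl(F(s,t)-F(t,s)\bigr).$$
Put $\theta=F-\lfloor F\rfloor\in[0,1)$ and define the integer
$$q(s)=\sum_t\bigl(\lfloor F(s,t)\rfloor-\lfloor F(t,s)\rfloor\bigr)=m(s)-\sum_t\theta(s,t)+\sum_t\theta(t,s).\tag{4}$$
The function $\theta$ vanishes off the edges. So property 2 gives
$$2\le q(s)\le N:=\rho|B_1|+7^d .$$

## 5. Proofs of Theorems A and B

Let $Q_s$ consist of $q(s)$ equally spaced points, the first and last being $s\pm b(s)e(s)$. This set has centroid $s$ and diameter $2b(s)\le\frac1{10}$.

**Lemma 3.** *Let $v_x$, $x\in X_0$, be a Borel equivariant family of uniformly bounded $\frac12$-Lipschitz vector fields. Then*
$$P_x=\bigcup_{s\in S_x}\bigl(Q_s+v_x(s)\bigr)$$
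*is a disjoint union, and $x\mapsto P_x$ is a Delone realization satisfying (a).*

*Proof.* Call $Q_s+v_x(s)$ the *cluster* of $s$. The centroids $s+v_x(s)$ are more than $\frac12$ apart, so distinct clusters are more than $\frac25$ apart. Points within a cluster are at least $1/(20N)$ apart. Every point of $\mathbb R^d$ is within $2+\sup|v_x|$ of $P_x$. So we have a Delone realization. Moreover, the cluster containing $u\in P_x$ is the set of points of $P_x$ within $\frac1{10}$ of $u$.

Suppose $P_x\triangle P_{x'}$ is finite. Then for all but finitely many $s\in S_x$, the cluster of $s$ equals the cluster of some $s'\in S_{x'}$. Comparing diameters gives $b_x(s)=b_{x'}(s')$. By (3), $x'=hx$ and $s'=hs$ for some $h\in G$. By freeness, $h$ does not depend on $s$.

By equivariance, $h$ maps the cluster of $s$ onto the cluster of $s'$, which is the same set. So $h$ fixes its centroid. Thus the isometry $h$ fixes every point of a relatively dense set. It is therefore the identity, and $x=x'$. ∎

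**Proof of Theorem A.** For each site $s$, put
$$\varphi_s=\Bigl(m(s)-\sum_t\theta(s,t)\Bigr)\frac{\mathbf 1_{W_s}}{m(s)}+\sum_t\theta(t,s)\frac{\mathbf 1_{W_t}}{m(t)} .$$
These functions are nonnegative, since $m(s)>7^d$. They sum to $1$ almost everywhere, since the $\theta$ terms cancel. By (4), $\rho\int\varphi_s=q(s)$. By property 3 of Lemma 2, $\varphi_s$ vanishes at distance greater than $4$ from $s$.

Apply Lemma 1 with $L=5$. The indices are the pairs $i=(s,u)$ with $u\in Q_s$, and the data are
$$\varphi_i=\varphi_s/q(s),\qquad u_i=u,\qquad s_i=s .$$
Use the resulting field $v_x$ in Lemma 3. This gives a Delone realization satisfying (a), whose points are $p_i=u_i+v_x(s_i)$. Since $\int\varphi_i=1/\rho$, identity (1) is (b), with $c\rho^{1/d}=\delta/5$.

For (c), write
$$\#(P_x\cap A)-\rho|A|=\rho\sum_i\int\varphi_i(y)\bigl(\mathbf 1_A(p_i)-\mathbf 1_A(y)\bigr)dy .$$
If the integrand is nonzero, the segment $[y,p_i]$ meets $\partial A$ and has length at most $5+5/\delta$. This proves (c), with $D\rho^{-1/d}=5+5/\delta$. Taking $A=B_R$ and letting $R\to\infty$ shows that the intensity is $\rho$. ∎

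**Proof of Theorem B.** Use Lemma 3 with $v=0$. Given $I$, let $n$ be least with $|I|\le R_n$. We have
$$\#(P_x\cap I)-\rho|I|=\sum_s\bigl(\#(Q_s\cap I)-\rho|W_s\cap I|\bigr).$$
The term of $s$ equals $\mathbf 1_I(s)(q(s)-m(s))$ unless $s$ is within $1$ of an endpoint of $I$. There are at most four such sites, and each contributes a bounded error.

By (4), edges with both ends in $I$ cancel in $\sum_{s\in I}(q(s)-m(s))$. Property 4 of Lemma 2 bounds the absolute value of this sum by $2n+3$. So the discrepancy is at most $2n$ plus an absolute constant.

If $n\ge1$, then $\omega(|I|)\ge\omega(R_{n-1})\ge2n-2$, which gives the stated bound. Since $R_n\ge4^n$, we also have $n=O(\log(2+|I|))$, so the intensity is $\rho$. ∎

## 6. Björklund's theorem and its corollaries

### The theorem

*Generation and maximal rigidity.* Let $A$ be a bounded Borel set, possibly empty. By (a), the Borel map $x\mapsto P_x\setminus A$ is injective on $X_0$. By Lusin–Souslin, it has Borel image and a Borel inverse. Hence $x$, and with it $P_x$, is a Borel function of $P_x\setminus A$.

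Part 2 of Björklund's theorem now follows from Theorem B with $\omega(t)=\log(2+t)$. For part 1, take the realization of Theorem A and put $\kappa=c\rho^{1/d}$.

*Spectrum.* If $\hat f\in C_c^\infty(B_\kappa)$, then $P_x(f)$ is constant by (b), so $\int|\hat f|^2d\sigma=0$. Hence
$$\sigma(B_\kappa)=0 .$$
In particular, $\sigma(B_\varepsilon)=o(\varepsilon^{2p})$ for all $p$ at once.

*Variance.* We use the standard Bessel bound $|\widehat{\mathbf 1_{B_R}}(\xi)|^2\le C_dR^{d-1}|\xi|^{-d-1}$. Let $f_j$ be the convolution of $\mathbf 1_{B_R}$ with a smooth probability density supported in $B_{1/j}$. Then $|\hat f_j|\le|\widehat{\mathbf 1_{B_R}}|$. Almost surely $P_x$ misses $\partial B_R$, and then $P_x(f_j)\to\#(P_x\cap B_R)$. The convergence is bounded, by uniform separation. Therefore
$$\operatorname{Var}\#(P_x\cap B_R)\le C_dR^{d-1}\int_{|\xi|\ge\kappa}|\xi|^{-d-1}d\sigma(\xi).$$
The integral is finite because $\sigma$ is translation bounded. This completes the proof of Björklund's theorem. ∎

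### The corollaries

The recoding statements in [B1, Corollaries 1.3–1.6] follow by taking $X$ to be the configuration space of the given point process. Their additional conclusions are obtained as follows.

*Linear rigidity of every order, $d\ge2$.* That a spectral gap forces rigidity goes back to Ghosh and Lebowitz [GL]. Let $\pi$ be a monomial of degree $j$, and let $\chi\in C_c^\infty$ equal $1$ near $0$. Put $f_R=\pi\cdot\chi(\cdot/R)$. Since $\widehat{\pi\chi}$ decays faster than any power,
$$\operatorname{Var}P_x(f_R)=R^{2j+2d}\int_{|\xi|\ge\kappa}|\widehat{\pi\chi}(R\xi)|^2d\sigma(\xi)\longrightarrow0 .$$
For bounded Borel $A$ and large $R$, we have $P_x(\pi\mathbf 1_A)=P_x(f_R)-P_x(f_R\mathbf 1_{A^c})$. So each centred moment inside $A$ is an $L^2$ limit of centred linear statistics outside $A$. This is the definition of linear rigidity.

*Bounded displacement, $d\ge2$.* If $A$ is a finite union of unit cubes of the integer grid, the right side of (c) is at most a constant $C_\rho$ times the number of boundary faces of $A$. By Laczkovich's criterion [La], this estimate gives a bijection from $P_x$ to $\rho^{-1/d}\mathbb Z^d$ that moves points a bounded distance.

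*Weak mixing.* If $d\ge2$ and $K\supset SO(d)$, the translation eigenvalues form a countable rotation-invariant set, which must be $\{0\}$. So ergodic translations are weakly mixing.

*Dimension one.* Theorem B gives $\operatorname{Var}\#(P_x\cap[0,R))\le(\omega(R)+C)^2$. Fix $f\in C_c^\infty((0,1))$ with $|\hat f|\ge1$ on $[-1,1]$, and put $f_\varepsilon(u)=f(\varepsilon u)$. Integration by parts gives
$$\Bigl|P_x(f_\varepsilon)-\rho\int f_\varepsilon\Bigr|\le\|f'\|_1\bigl(\omega(1/\varepsilon)+C\bigr).$$
Since $|\hat f_\varepsilon|\ge1/\varepsilon$ on $[-\varepsilon,\varepsilon]$, we get $\sigma([-\varepsilon,\varepsilon])=O\bigl(\varepsilon^2\omega(1/\varepsilon)^2\bigr)$.

### A mixing stealthy process

**Corollary.** *For every $d\ge2$ there is a stealthy Delone point process on $\mathbb R^d$ that is invariant under all isometries and equivariantly isomorphic to the Poisson process. In particular, it is mixing.*

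*Proof.* Almost surely, distinct pairs of Poisson points have distinct distances. An isometry preserving the configuration then preserves every pair, hence fixes every point of the configuration, hence is the identity. So the Poisson action of $\mathbb R^d\rtimes O(d)$ is essentially free, and Theorem A applies. ∎
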